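\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ga}{\Gamma}
\newcommand{\Th}{\Theta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}

\title{Ulrich bundles on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $L$ be an ample line bundle on an abelian variety $A$ of dimension $g$.
A nonzero vector bundle $E$ on $A$ is an {\it Ulrich bundle} for $L$ if
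$$H^*(A,E\ot L^{-j})=0\qquad\text{for } j=1,\dots,g.$$
When $L$ is very ample, this means that the direct image of $E$ under a finite
linear projection $A\to\PP^g$ is a trivial bundle. Eisenbud and Schreyer
\cite{ESW} asked whether every embedded projective variety carries a sheaf
with this property. In characteristic zero the answer is negative already for
smooth surfaces (see Anghel \cite{An}). For abelian varieties we show that it
is positive, with a rank that is independent of the polarization:
{\it for every $g$ there is an integer $R(g)$ such that every abelian variety
of dimension $g$ has an Ulrich bundle of rank $R(g)$ for every ample line
bundle.} By \cite{ESW} and \cite{ES2} it follows that, in any projective
embedding of $A$, the $R(g)$-th power of the Chow form is the determinant of a
matrix of linear forms in the Pl\"ucker coordinates, and the cone of
cohomology tables of coherent sheaves on $A$ is that of $\PP^g$. Our value of
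$R(g)$ is very large and we do not determine the optimal one. We do show that
it must grow at least exponentially.

For abelian surfaces, Ulrich bundles of rank two were constructed by
Beauville \cite{Be}, and the Chern characters of all Ulrich bundles were
described by Coskun, Nuer and Yoshioka \cite{CNY}. In higher dimension the
general case was open. Bundles without intermediate cohomology are studied in
\cite{MB}. In positive characteristic Pine obtained weakly Ulrich bundles on all
smooth projective varieties \cite{Pi1}, and Ulrich bundles for certain
polarizations of abelian varieties isogenous to products of elliptic curves
\cite{Pi2}.

Eisenbud and Schreyer \cite{ES1} produce bundles on $\PP^g$ with $g$ prescribed
acyclic twists as direct images of line bundles on $(\PP^1)^g$. We pull the
covering $(\PP^1)^g\to\PP^g$ back to $A$, and replace the line bundle by the
kernel of a general map between sums of line bundles. The acyclicity of each
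twist is deduced from the semistability of a multiplication map on cohomology.
This use of semistability goes back to Faltings \cite{Fa} and, for Kronecker
modules, to \'Alvarez-C\'onsul and King \cite{AK}. The main point is to prove
semistability for cohomology of intermediate degree. In this way we get an
Ulrich bundle for one fixed multiple of a principal polarization. Isogenies,
which rescale polarizations as in \cite{JP}, then give the theorem.

The ground field $k$ is algebraically closed, of arbitrary characteristic.
On an elliptic curve $L\ot P$ is an Ulrich bundle for any nontrivial
$P\in\Pic^0(A)$, so we assume that $g\ge2$.

\section{A covering of a principally polarized abelian variety}

In the first three sections $\Th$ is a symmetric ample line bundle on $A$ with
$\chi(\Th)=1$. The line bundle $H=\Th^3$ is very ample. A general linear
projection gives a finite, flat, generically \'etale morphism
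$\pi:A\to\PP^g$ with $\pi^*\OO(1)=H$. Its degree is $r=3^g\,g!$.

\begin{lem}\label{split}
There are integers $1\le c_1\le\dots\le c_r\le g$, depending only on $g$, such
that for every nontrivial $P\in\Pic^0(A)$
$$\pi_*P\simeq\bigoplus_{\nu=1}^r\OO(-c_\nu).$$
The sheaf $(\pi_*\OO_A)(g+1)$ is globally generated.
\end{lem}

\begin{proof}
The line bundle $P\ot H^t$ has cohomology only in degree $0$ if $t>0$, only in
degree $g$ if $t<0$, and none if $t=0$ (see \cite[\S\S8, 16]{Mu}). By
Horrocks' criterion $\pi_*P$ is a sum of line bundles $\OO(-c_\nu)$. These are
acyclic, so $1\le c_\nu\le g$. The Hilbert polynomials of
$\OO(-1),\dots,\OO(-g)$ are linearly independent, so the $c_\nu$ are determined
by $\chi(P\ot H^t)=(3t)^g$. Finally, $\pi_*\OO_A$ is $(g+1)$-regular, because
positive powers of $H$ have no higher cohomology.
\end{proof}

Put $Q=(\PP^1)^g$. For $e\in\Z^g$ let $\OO(e)$ be the corresponding line bundle
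on $Q$, and let $\one=(1,\dots,1)$. The quotient by the symmetric group
$\sigma:Q\to\PP^g$ is finite and flat of degree $g!$, and
$\sigma^*\OO(1)=\OO(\one)$. It is \'etale outside the discriminant
$\Delta\subset\PP^g$, which is an irreducible hypersurface. After composing
$\pi$ with a projective transformation we may assume that $\pi$ is \'etale over
the generic point of $\Delta$. Let
$$Y=A\times_{\PP^g}Q,$$
with projections $f:Y\to A$ and $\rho:Y\to Q$. They are finite and flat of
degrees $g!$ and $r$, and $f^*H=\rho^*\OO(\one)$.

\begin{lem}\label{field}
The generic fibre of the sheaf of algebras $\rho_*\OO_Y$ is a field.
\end{lem}

\begin{proof}
This fibre is $k(A)\ot_{k(\PP^g)}k(Q)$. Since $k(Q)$ is Galois over
$k(\PP^g)$, it suffices to show that the intersection $F=k(A)\cap k(Q)$, taken
in an algebraic closure, equals $k(\PP^g)$. As a subfield of $k(Q)$, the field
$F$ is unramified along every prime divisor other than $\Delta$. As a subfield
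of $k(A)$, it is unramified along $\Delta$. The assertion follows from purity
of the branch locus, since $\PP^g$ is simply connected.
\end{proof}

For nontrivial $P\in\Pic^0(A)$ and $e,m\in\Z^g$ put
$$N_P(e)=f^*P\ot\rho^*\OO(e),\qquad \Ga(m)=H^0(Y,\rho^*\OO(m)).$$
By flat base change
\begin{equation}\label{push}
\rho_*N_P(e)\simeq\bigoplus_{\nu=1}^r\OO(e-c_\nu\one).
\end{equation}
Suppose that $|e_l|\ge g$ for all $l$. By the K\"unneth formula, $N_P(e)$ has
exactly one nonzero cohomology group, and its degree is the number of negative
coordinates of $e$. We denote this group by $V_P(e)$. Thus
\begin{equation}\label{dim}
\dim V_P(e)=\sum_{\nu=1}^r\ \prod_{l=1}^g|e_l-c_\nu+1|.
\end{equation}
If $e+m$ satisfies the same condition and has the same signs as $e$, we have a
multiplication map
\begin{equation}\label{mult}
\Ga(m)\ot V_P(e)\to V_P(e+m).
\end{equation}

The relative dualizing sheaf of $\pi$ is $H^{g+1}$, so
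$(\pi_*P)^\vee\simeq\pi_*(P^{-1}\ot H^{g+1})$ as $\pi_*\OO_A$-modules. Pulling
back by $\sigma$ and applying Serre duality on $Q$, we get
\begin{equation}\label{dual}
V_P(e)^*\simeq V_{P^{-1}}((g-1)\one-e).
\end{equation}
Under these isomorphisms the transpose of multiplication by an element of
$\Ga(m)$ is multiplication by the same element.

\section{Semistability of multiplication maps}

By the {\it density} of a subspace $S\subset V$ we mean $\dim S/\dim V$. The
density of a subset of a finite set is defined in the same way.

\begin{defi}
Let $\Ga,V,V'$ be nonzero finite-dimensional vector spaces. A linear map
$\Ga\ot V\to V'$ is {\it semistable} if, for every subspace $S\subset V$, the
image $\Ga S\subset V'$ of $\Ga\ot S$ has density at least that of $S$.
\end{defi}

We use the following result from invariant theory. {\it Let $X_1,\dots,X_s$ be
$N\times N$ matrices over $k$, with $N\ge2$, such that
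$\dim\sum_iX_i(U)\ge\dim U$ for every subspace $U\subset k^N$. Then for every
$t\ge N-1$ there are $t\times t$ matrices $T_i$ such that $\sum_iX_i\ot T_i$ is
invertible.} Indeed, by King's criterion \cite[Proposition 3.1]{Ki} the
hypothesis says that $(X_i)$ is not in the null cone for the action of
$\operatorname{SL}_N\times\operatorname{SL}_N$. The conclusion is then a
theorem of Derksen and Makam \cite[Theorem 1.8]{DM}.

\begin{lem}\label{matrix}
Let $\Ga\ot V\to V'$ be semistable, with $n=\dim V\ge2$ and $n'=\dim V'$. For
every $t\ge nn'$ there is a matrix with entries in $\Ga$ which defines an
isomorphism $V^{\oplus tn'}\to (V')^{\oplus tn}$.
\end{lem}

\begin{proof}
Consider the maps $V\ot k^{n'}\to V'\ot k^{n}$ given by all $n\times n'$
matrices with entries in $\Ga$. For a subspace $U$ of the source, let
$S\subset V$ be the smallest subspace with $U\subset S\ot k^{n'}$. The images
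of $U$ span $\Ga S\ot k^n$, and $n\dim\Ga S\ge n'\dim S\ge\dim U$. So the
result just quoted applies with $N=nn'$.
\end{proof}

\begin{thm}\label{ss}
For $0<\eps<1$ there is a number $d_0=d_0(g,\eps)$ with the following
property. Let $d\ge d_0$, and let $e,m\in\Z^g$ be such that, for every $l$, the
integers $e_l$ and $e_l+m_l$ have the same sign and
$$m_l,\ |e_l|,\ |e_l+m_l|\in[\eps d,\ d/\eps].$$
Then the map \eqref{mult} is semistable for every nontrivial $P\in\Pic^0(A)$.
\end{thm}

\begin{proof}
Throughout the proof $d$ is large, and all constants depend only on $g$ and
$\eps$. Write $V=V_P(e)$, $V'=V_P(e+m)$ and $\Ga=\Ga(m)$. Suppose that
$S\subset V$ has density $\theta$, while $\Ga S$ has density $\theta'<\theta$.

We may assume that $\theta'<1/2$. Otherwise consider the annihilator
$(\Ga S)^\perp\subset (V')^*$. It has density $1-\theta'$, and $\Ga$ maps it
into $S^\perp$, which has density $1-\theta<1-\theta'\le1/2$. By \eqref{dual}
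this is a counterexample of the same form, with $P^{-1}$ and $\eps/2$ in place
of $P$ and $\eps$. Next, if $\theta>2/3$ we replace $S$ by a subspace of
density between $1/2$ and $2/3$. Thus we may assume that
$$\theta'<\theta\le 2/3.$$

We estimate $\theta'$ by counting leading terms at the generic point of $Q$.
Extend scalars to $K=k(Q)$, which does not change the dimensions of $S$ and
$\Ga S$. The generic point of $Q$ defines a $K$-point $\xi$ of $Q_K$. On the
$l$-th factor of $Q_K$ choose an affine coordinate $z_l$ vanishing at $\xi_l$,
and trivialize $\OO(1)$ by the section vanishing at $z_l=\infty$. Put
\begin{equation}\label{box}
I(n)=\begin{cases}\{0,\dots,n\},& n\ge0,\\ \{n+1,\dots,-1\},& n\le-2,\end{cases}
\qquad B(e)=\prod_{l=1}^gI(e_l).
\end{equation}
The \v Cech complex shows that the cohomology of $\OO(e)$ has the basis
$z^\alpha$, $\alpha\in B(e)$. To multiply a class by a section of $\OO(m)$, one
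multiplies the Laurent polynomials and drops the monomials with exponents
outside $B(e+m)$.

Set $B_\nu=B(e-c_\nu\one)$ and $B'_\nu=B(e+m-c_\nu\one)$. By \eqref{push}, the
space $V$ has a basis indexed by the pairs $(\alpha,\nu)$ with
$\alpha\in B_\nu$, and similarly for $V'$. All sides of these boxes have length
comparable to $d$, so
\begin{equation}\label{size}
r|B_\nu|=(1+O(1/d))\dim V,\qquad r|B'_\nu|=(1+O(1/d))\dim V'.
\end{equation}
Order the pairs $(\alpha,\nu)$ lexicographically, comparing
$\alpha_1,\dots,\alpha_g$ first and $\nu$ last. The {\it leading index} of a
nonzero vector is the smallest pair occurring in it. The dimension of a
subspace equals the number of distinct leading indices of its vectors. Let
$T_\nu\subset B_\nu$ be the set of all $\alpha$ such that $(\alpha,\nu)$ is the
leading index of a vector of $S$, and let $\theta_\nu$ be the density of
$T_\nu$. Then
\begin{equation}\label{aver}
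\sum_\nu\theta_\nu|B_\nu|=\dim S=\theta\sum_\nu|B_\nu|.
\end{equation}

Put $m'=m-(g+1)\one$. By Theorem A of the Appendix there is a constant
$0<\gamma\le1$ such that, for $n=m$ and for $n=m'$, the subset
$$T_\nu[n]=(T_\nu+B(n))\cap B(e+n-c_\nu\one)$$
has density at least $\theta_\nu+\gamma\theta_\nu(1-\theta_\nu)$ in
$B(e+n-c_\nu\one)$. We distinguish two cases.

Suppose first that $\theta\le1/(4r)$. By \eqref{size} and \eqref{aver},
$\theta_\nu\le1/2$ for all $\nu$. Let $s\in S$ have leading index
$(\alpha,\nu)$, and let $\beta\in B(m)$ satisfy $\alpha+\beta\in B'_\nu$. Then
$z^\beta s\in\Ga S$ has leading index $(\alpha+\beta,\nu)$. Therefore
$$\dim\Ga S\ \ge\ \sum_\nu|T_\nu[m]|\ \ge\ (1+\gamma/2)\sum_\nu\theta_\nu|B'_\nu|.$$
By \eqref{size} and \eqref{aver} this gives
$\theta'\ge(1+\gamma/2)(1-O(1/d))\,\theta>\theta$, a contradiction.

Suppose now that $\theta>1/(4r)$. A section $y\in\Ga((g+1)\one)$ acts on the
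sum \eqref{push} by an $r\times r$ matrix $y(z)$ of polynomials in
$z_1,\dots,z_g$. Its constant term $y(0)$ is the action of $y$ on the fibre
$K^r$ at $\xi$, that is, on the generic fibre of $\rho_*N_P(e)$. By Lemma
\ref{field}, this fibre is a one-dimensional vector space over the field
$(\rho_*\OO_Y)_\xi$. By the last assertion of Lemma \ref{split}, every element
of this field occurs as $y(0)$. Hence any nonzero vector of $K^r$ is sent to
any prescribed vector by a suitable $y(0)$.

By \eqref{aver} we can choose $\nu$ with $\theta_\nu\ge\theta$. Let $s\in S$
have leading index $(\alpha,\nu)$. Then
$$s=s_\alpha z^\alpha+(\text{terms with larger exponents}),\qquad 0\ne s_\alpha\in K^r.$$
Let $\beta\in B(m')$ be such that $\alpha+\beta$ lies in all the boxes
$B'_1,\dots,B'_r$. We have $z^\beta y\in\Ga$, and
$$z^\beta y\cdot s=y(0)s_\alpha\, z^{\alpha+\beta}+(\text{terms with larger exponents}).$$
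Varying $y$, we see that all $r$ pairs $(\alpha+\beta,1),\dots,(\alpha+\beta,r)$
are leading indices of vectors of $\Ga S$. This applies to all but
$O(d^{g-1})$ elements $\alpha+\beta$ of $T_\nu[m']$, so
$$\dim\Ga S\ge r\,|T_\nu[m']|-O(d^{g-1}).$$
The box $B(e+m'-c_\nu\one)$ has $(1+O(1/d))\dim V'/r$ elements, and the
function $x+\gamma x(1-x)$ is increasing on $[0,1]$. Since
$1/(4r)<\theta\le2/3$, we obtain
$$\theta'\ \ge\ \theta+\gamma\theta(1-\theta)-O(1/d)\ \ge\
\theta+\frac{\gamma}{12r}-O(1/d)\ >\ \theta.$$
This is again a contradiction.
\end{proof}

\section{Kernel bundles}

We look for a map between sums of line bundles on $Y$ which induces an
isomorphism on cohomology after each of $g$ twists. The first task is to make
the dimensions match. Let $u_1,\dots,u_g$ be the standard basis of $\Z^g$. For
$0\le\eta<1/4$ put
$$v=\left(1+\tfrac14,\ 2+\tfrac14,\ \dots,\ g+\tfrac14\right),\qquad
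w_i=v+\eta\one+\tfrac14u_i\quad(1\le i\le g).$$
The $l$-th coordinates $v_l$ and $w_{il}$ of these vectors lie in
$[l+\frac14,l+\frac34]$. Consider the $g\times g$ matrix
$$\Lambda_{ij}(\eta)=\prod_{l=1}^g\frac{w_{il}-j}{v_l-j}.$$

\begin{lem}\label{cauchy}
For small $\eta$ the matrix $\Lambda(\eta)$ is invertible, and the solution of
the system $\sum_ix_i\Lambda_{ij}(\eta)=1$, $j=1,\dots,g$, has all $x_i>0$.
\end{lem}

\begin{proof}
Both conditions are open, so it suffices to treat $\eta=0$. In this case
$\Lambda_{ij}=1+\frac1{4(v_i-j)}$. Consider the partial fraction expansion
$$F(t)=\frac{\prod_j(j-t)}{\prod_l(v_l-t)}=1-\sum_i\frac{\kappa_i}{v_i-t},\qquad
\kappa_i=-\frac{\prod_j(j-v_i)}{\prod_{l\ne i}(v_l-v_i)}.$$
The last two products have signs $(-1)^i$ and $(-1)^{i-1}$, so $\kappa_i>0$.
Since $F(j)=0$, we have $\sum_i\kappa_i\Lambda_{ij}=\frac14+\sum_i\kappa_i$ for
every $j$. This gives a positive solution.

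Suppose that $\sum_ix_i\Lambda_{ij}=0$ for all $j$. The rational function
$\sum_ix_i\bigl(1+\frac1{4(v_i-t)}\bigr)$ then vanishes at $1,\dots,g$, so it
equals $CF(t)$ for a constant $C$. Hence $\sum_ix_i=C$ and $x_i=-4C\kappa_i$.
This forces $C=0$, and so all $x_i$ vanish.
\end{proof}

\begin{prop}\label{multiple}
There are positive integers $n$ and $R_0$, depending only on $g$, such that $A$
has an Ulrich bundle of rank $R_0$ for $\Th^{n^2}$.
\end{prop}

\begin{proof}
Fix a nontrivial $P\in\Pic^0(A)$ and a rational $\eta>0$ as in Lemma
\ref{cauchy}. Take $n=3\ell$ and $d=3\ell^2$, so that $\Th^{n^2}=H^d$. Here
$\ell$ is a large integer such that $dv$ and all $dw_i$ lie in $\Z^g$. Put
$$M_0=N_P(dv),\qquad M_i=N_P(dw_i)\quad(1\le i\le g).$$
For $0\le i\le g$ and $1\le j\le g$, the line bundle $M_i\ot f^*H^{-jd}$ has
cohomology only in degree $j-1$. Denote this cohomology group by $V_{ij}$ and
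its dimension by $n_{ij}$. Thus $V_{0j}=V_P(d(v-j\one))$ and
$V_{ij}=V_P(d(w_i-j\one))$ for $i\ge1$.

By \eqref{dim}, the ratio $n_{ij}/n_{0j}$ tends to $\Lambda_{ij}(\eta)$ as
$d\to\infty$. So for large $d$ there are positive rational numbers $x_i$ with
\begin{equation}\label{match}
\sum_{i=1}^gx_in_{ij}=n_{0j},\qquad j=1,\dots,g.
\end{equation}
By Theorem \ref{ss}, applied with $\eps=\min(\eta,1/(g+1))$, for large $d$ all
the maps
$$\Hom(M_0,M_i)\ot V_{0j}\to V_{ij},\qquad 1\le i,j\le g,$$
are semistable. Fix such a $d$. It can be chosen in terms of $g$ alone, and
then the numbers $n_{ij}$ and $x_i$ also depend only on $g$.

Formula \eqref{dim} gives $n_{i1}>n_{01}$ for $i\ge1$, so $\sum_ix_i<1$. Choose
a positive integer $a$ such that each $b_i=ax_i$ is an integer divisible by
$n_{0j}^2n_{ij}$ for all $j$, and such that $a-b\ge g$, where $b=\sum_ib_i$.
Consider the vector space of all maps
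$$\varphi:M_0^{\oplus a}\to\bigoplus_{i=1}^gM_i^{\oplus b_i}.$$

Fix $j$, and put $a_{ij}=b_in_{ij}/n_{0j}$. By \eqref{match} we have
$\sum_ia_{ij}=a$. Lemma \ref{matrix}, with $t=b_i/n_{0j}$, gives for each $i$ a
map $M_0^{\oplus a_{ij}}\to M_i^{\oplus b_i}$ which induces an isomorphism
$V_{0j}^{\oplus a_{ij}}\to V_{ij}^{\oplus b_i}$. The direct sum of these maps
is a $\varphi$ which induces an isomorphism on all cohomology after twisting by
$f^*H^{-jd}$. This is a Zariski open condition on $\varphi$. Hence a general
$\varphi$ satisfies it for all $j=1,\dots,g$ at once.

A general $\varphi$ is also surjective. Indeed, the line bundles
$M_i\ot M_0^{-1}$ are globally generated, and the $b\times a$ matrices of rank
less than $b$ have codimension $a-b+1>\dim Y$. So $G=\ker\varphi$ is a vector
bundle of rank $a-b$, and
$$H^*(A,f_*G\ot H^{-jd})=H^*(Y,G\ot f^*H^{-jd})=0,\qquad j=1,\dots,g.$$
Since $f$ is finite and flat, $f_*G$ is a vector bundle of rank $R_0=g!\,(a-b)$.
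\end{proof}

\section{Arbitrary polarizations}

Let $n$ and $R_0$ be as in Proposition \ref{multiple}, and put
$R(g)=n^{2g}R_0$.

\begin{thm}\label{main}
Every abelian variety $A$ of dimension $g$ has an Ulrich bundle of rank $R(g)$
for every ample line bundle $L$.
\end{thm}

\begin{proof}
Suppose first that $L=\Th$ has $\chi(\Th)=1$. After a translation we may assume
that $\Th$ is symmetric. Then $[n]^*\Th\simeq\Th^{n^2}$, where $[n]$ is
multiplication by $n$. If $F$ is the bundle of Proposition \ref{multiple}, then
$$H^*(A,[n]_*F\ot\Th^{-j})=H^*(A,F\ot\Th^{-jn^2})=0,\qquad j=1,\dots,g.$$
So $[n]_*F$ is an Ulrich bundle of rank $R(g)$ for $\Th$.

In general there are an isogeny $q:A\to A_0$ and an ample line bundle $\Th$ on
$A_0$ with $\chi(\Th)=1$ and $q^*\Th\simeq L$ (see \cite[\S23]{Mu}). Let $E_0$
be an Ulrich bundle of rank $R(g)$ for $\Th$. The set
$$U=\{P\in\Pic^0(A_0):\ E_0\ot P\text{ is an Ulrich bundle for }\Th\}$$
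is open by semicontinuity, and it is nonempty. The regular representation of
the commutative finite group scheme $\ker q$ has a filtration whose quotients
are characters. Hence $q_*\OO_A$ has a filtration whose quotients are torsion
line bundles $P_1,\dots,P_s\in\Pic^0(A_0)$. Since $\Pic^0(A_0)$ is irreducible,
we can choose $P$ with $P\ot P_i\in U$ for all $i$. Then $E=q^*(E_0\ot P)$ has
rank $R(g)$, and
$$H^*(A,E\ot L^{-j})=H^*(A_0,E_0\ot P\ot q_*\OO_A\ot\Th^{-j})=0$$
for $j=1,\dots,g$.
\end{proof}

\begin{rem}
Let $X$ be a smooth projective variety with a finite surjective morphism
$h:A\to X$, for example an \'etale quotient of $A$, and let $L$ be ample on
$X$. Then $h_*$ takes an Ulrich bundle for $h^*L$ to an Ulrich bundle for $L$.
\end{rem}

Finally, we bound the rank from below. By the prime number theorem, the next
result shows that on a very general principally polarized abelian variety every
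Ulrich bundle for the very ample line bundle $\Th^3$ has rank at least
$\exp((1+o(1))g)$.

\begin{prop}
Let $(A,\Th)$ be a very general principally polarized abelian variety of
dimension $g$ over $\C$. The rank $R$ of an Ulrich bundle $E$ for $\Th^m$ is
divisible by every prime $p\le g$ which does not divide $m(g+1)$.
\end{prop}

\begin{proof}
Put $\vartheta=c_1(\Th)$. By Mattuck's theorem \cite{Ma}, every algebraic class
of codimension $h$ on $A$ is a rational multiple of $\vartheta^h$. The class
$\vartheta^h/h!$ is integral and indivisible, and Chern characters on a torus
are integral by the K\"unneth formula in topological $K$-theory. So
$\ch_h(E)=a_h\vartheta^h/h!$ with $a_h\in\Z$. By Riemann--Roch
$$\sum_{h=0}^g\binom gh a_ht^{g-h}=\chi(E\ot\Th^t)=R\prod_{j=1}^g(t+mj).$$
Thus $\binom gh$ divides $Rm^hs_h$, where $s_h$ is the coefficient of $x^h$ in
$\prod_{j=1}^g(1+jx)$.

Write $g=up+w$ with $u\ge1$ and $0\le w\le p-2$. Then
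$$\prod_{j=1}^g(1+jx)\equiv(1-x^{p-1})^u\prod_{j=1}^w(1+jx)\pmod p.$$
Let $p^\mu$ be the largest power of $p$ dividing $u$, and take $h=(p-1)p^\mu$.
The last product has degree less than $p-1$, so
$s_h\equiv\pm\binom u{p^\mu}\not\equiv0\pmod p$. In base $p$, the digit of $h$
at $p^\mu$ is $p-1$, while that of $g$ is $w$ if $\mu=0$ and $0$ otherwise. By
Lucas' theorem $p$ divides $\binom gh$. Hence $p$ divides $R$.
\end{proof}

\bigskip

\centerline{\bf Appendix. Expansion of subsets of a box}

\bigskip

We keep the notation \eqref{box}. The following estimate shows that
multiplication by all monomials of a given multidegree increases the density of
a set of monomials, in every cohomological degree.

\begin{thmA}
Let $e,m\in\Z^g$. Suppose that, for every $l$, we have $m_l>0$, and the integers
$e_l$ and $e_l+m_l$ are either both $\ge0$ or both $\le-2$. Put
$$\mu=\min_l\frac{m_l}{\max(|I(e_l)|,\,|I(e_l+m_l)|)}.$$
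If $T\subset B(e)$ has density $\theta$, then $T^+=(T+B(m))\cap B(e+m)$ has
density at least $\theta+\frac\mu g\,\theta(1-\theta)$ in $B(e+m)$.
\end{thmA}

\begin{proof}
Note that $\mu<1$. Consider first the case of one coordinate. Put $N=|I(e)|$,
and assume that $T$ is nonempty. If $e\ge0$, then $|I(e+m)|=N+m$ and
$|T^+|\ge|T|+m$. So the density of $T^+$ is at least
$$\frac{\theta N+m}{N+m}=\theta+\mu(1-\theta).$$
If $e\le-2$, then $|I(e+m)|=N-m$. Let $U$ be the complement of $T^+$ in
$I(e+m)$. If $U$ is empty there is nothing to prove. Otherwise the set of
differences $U-\{0,\dots,m\}$ has at least $|U|+m$ elements, lies in $I(e)$,
and is disjoint from $T$. Hence $|T|\le N-m-|U|=|T^+|$, and the density of
$T^+$ is at least $\theta N/(N-m)\ge\theta+\mu\theta$. In both cases the
density grows by at least $\mu\theta(1-\theta)$.

In general, $T^+$ is obtained from $T$ by performing the one-dimensional
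operation in each of the $g$ directions, in any order. No step decreases the
density. Let $\chi$ be the characteristic function of $T$. On the space of real
functions on $B(e)$, with the inner product given by the uniform probability
measure, let $E_l$ be the operator of averaging over the $l$-th coordinate. If
we start with the $l$-th direction, then by the one-dimensional case the first
step increases the density by at least $\mu$ times the mean of
$(E_l\chi)(1-E_l\chi)$. This mean equals $\langle\chi,(1-E_l)\chi\rangle$.

The $E_l$ are commuting orthogonal projections, so
$\sum_l(1-E_l)\ge1-\prod_lE_l$. This gives the Efron--Stein inequality
\cite{EfS}
$$\sum_{l=1}^g\langle\chi,(1-E_l)\chi\rangle\ \ge\
\Bigl\langle\chi,\Bigl(1-\prod_lE_l\Bigr)\chi\Bigr\rangle=\theta(1-\theta).$$
It remains to start with a direction $l$ for which the summand is largest.
\end{proof}

\end{document}
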